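\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\MM}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sz}{\operatorname{s}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\len}{\operatorname{len}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Strong asymptotics for Fuchsian systems of arbitrary order with varying parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the solutions of a Fuchsian system $Y'=nA_n(z)Y$ of arbitrary size as $n\to\infty$, assuming that $A_n$ converges and that the limiting spectral curve is connected and simply branched. Along any path, and up to an error smaller than any prescribed exponential, the solutions are shown to be finite sums of Liouville--Green terms, with integer coefficients that depend only on the curve. The proof matches the system, one exponential order at a time, with a Riemann--Hilbert problem on a finite network of Stokes lines. It follows that for almost every system the growth exponents of the monodromy and the limiting zero distribution of the Floquet solutions exist and are determined by the spectral curve. When local exponents are exponentially close to resonance, the rates of approach enter as well, as they do for Jacobi polynomials.
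\end{abstract}

\section{Introduction}

We consider a system of $r\ge2$ linear differential equations
\begin{equation}\label{sys}
Y'(z)=nA_n(z)Y(z),\qquad A_n(z)=\sum_{k=1}^m\frac{A_{k,n}}{z-a_k},
\end{equation}
with fixed poles and with residues that converge, $A_{k,n}\to A_k$. Our aim is to describe the analytic continuation of its solutions along arbitrary paths as $n\to\infty$, and to deduce the limiting behavior of their zeros.

The basic example is the Jacobi polynomial $y=P_n^{(\alpha_n,\beta_n)}$ with parameters proportional to the degree. The vector $(y,(z-1)y'/n)^t$ solves \eqref{sys} with
\[
nA_n(z)=\frac1{z-1}\begin{pmatrix}0&n\\0&-\alpha_n\end{pmatrix}
+\frac1{z+1}\begin{pmatrix}0&0\\n+\alpha_n+\beta_n+1&-\beta_n-1\end{pmatrix}.
\]
Kuijlaars and Mart\'{\i}nez-Finkelshtein \cite{KM} analyzed it when $\alpha_n/n$ and $\beta_n/n$ have limits in $(-1,0)$ whose sum is less than $-1$. They found that in each region of the plane the polynomial is a sum of two Liouville--Green terms, with coefficients that are rational in $e^{2\pi i\alpha_n}$ and $e^{2\pi i\beta_n}$. Hence the zeros are governed by the spectral curve alone, unless one of $\alpha_n$, $\beta_n$, $\alpha_n+\beta_n$ is exponentially close to an integer, in which case the rate of approach matters too. The same effect occurs for Laguerre polynomials \cite{KMc}. We show that this picture holds for systems of any order with any number of poles.

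For $r=2$ the connection problem can be solved by the complex WKB method \cite{Fe,Vo}. Multiple orthogonal and generalized hypergeometric polynomials, however, lead to $r\ge3$; see for instance \cite{MRS}. Results on their zeros, and on related families, typically use real-rootedness \cite{MMP} or an explicit contour integral \cite{BHS,HS}, or concern an exterior region \cite{Sh}. The obstacle to a general theory was found by Berk, Nevins and Roberts \cite{BNR}. For $r\ge3$ Stokes lines cross, each crossing may emit a new line, and the process need not stop. The resulting configurations were studied by Aoki, Kawai and Takei \cite{AKT}. Gaiotto, Moore and Neitzke \cite{GMN} organized them into spectral networks, which give a conjectural formula for the monodromy; see \cite{HN}.

Rigorous asymptotics are available along paths on which the order of dominance of the exponentials does not change \cite{KNPS,Mo}, in domains that satisfy geometric conditions ensuring Borel summability \cite{Ne}, and for a globally diagonal leading term \cite{Si}. Katzarkov, Noll, Pandit and Simpson \cite{KNPS} proved that, along an ultrafilter, the growth exponents of the monodromy are distances in a Euclidean building, and they proposed that generically these depend only on the spectral curve. Closest to the present work in spirit are the papers of Kuwagaki, who constructed spectral networks for generic data \cite{Ku2} and attached sheaves over a Novikov ring to equations with a small parameter \cite{Ku1}. To our knowledge, for $r\ge3$ and a general path even the existence of the growth exponent has remained open.

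Our main result, Theorem \ref{strong}, gives the connection formula to every exponential order and needs no genericity of periods. Theorems \ref{weak1} and \ref{weak2} deduce the existence of the growth exponents and of the limiting zero distributions. We do not prove Borel summability, and we do not treat singular spectral curves.

The results are stated in Section 2, and a lemma on generic curves is proved in Section 3. In Section 4 we construct a model Riemann--Hilbert problem that depends only on the curve. In Section 5 we transform \eqref{sys} into this model, and Section 6 contains the proofs of the theorems.

Several ideas are borrowed. Jumps are pushed in the direction in which they decay, as in the method of Deift and Zhou \cite{DZ}. The algebra of paths and the jump factors are those of \cite{GMN}, and the addition of new lines order by order goes back to Kontsevich and Soibelman \cite{KS}. Growth rates are treated as non-Archimedean norms as in \cite{KNPS}. Section 5 can be viewed as an elementary analogue of the classification of sheaves with given microsupport by local systems of rank one; compare \cite{Gu}.

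\section{Statement of results}

\subsection{Geometry of the problem}

Let $A=\lim A_n$. We count $a_0=\infty$ as a pole, with residue $A_{0,n}=-\sum_{k\ge1} A_{k,n}$, and put $C=\overline\C\setminus\{a_0,\dots,a_m\}$. The eigenvalues $\lambda_1,\dots,\lambda_r$ of $A(z)\,dz$ are multivalued differentials. The following is assumed throughout.
\begin{enumerate}
\item[(H1)] For each $k$, the matrices $A_{k,n}$ and their limit $A_k$ are diagonalizable, and their eigenvalues have the same multiplicities.
\item[(H2)] The differentials $\lambda_i-\lambda_j$, $i\ne j$, have no zeros on $\overline\C$ except at finitely many points of $C$. At these \emph{branch points} the discriminant of $A(z)$ has a simple zero. The compact Riemann surface $\Sigma$ of the eigenvalues is connected.
\end{enumerate}
Thus $\pi:\Sigma\to\overline\C$ has $r$ sheets and is unramified over the poles, and the $\lambda_i$ are the branches of one differential $\lambda$ on $\Sigma$. We call $(\Sigma,\lambda)$ the \emph{spectral curve}. Let $\Sigma^\circ=\pi^{-1}(C)$, and let $\Sigma^*$ be $\Sigma^\circ$ without the ramification points. The points over $z$ are denoted by $z^{(1)},\dots,z^{(r)}$. The \emph{size} of a path or cycle $\sigma$ in $\Sigma^\circ$ is
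\[
\sz(\sigma)=\Re\int_\sigma\lambda .
\]
At a point over $a_k$ the residue of $\lambda$ is the limit of an eigenvalue $\theta_n$ of $A_{k,n}$. We call $\mu_n=e^{2\pi in\theta_n}$ the \emph{multiplier} of that point. The multipliers over $a_k$ are the eigenvalues of the monodromy of \eqref{sys} around $a_k$.

We say that the curve is \emph{generic} if $\sz(\sigma)\ne0$ for every non-zero $\sigma\in H_1(\Sigma^\circ,\Z)$.

\begin{lemma}\label{ae}
Let $m\ge2$. For almost every $(A_1,\dots,A_m)$, all residues have simple eigenvalues, {\rm(H2)} holds and the curve is generic.

If simple eigenvalues of the residues and a countable set $\Lambda\subset\mathbb R$ are prescribed, then almost every curve with these eigenvalues that satisfies {\rm(H2)} has the property
\begin{equation}\label{G}
\sz(\sigma)\notin\Lambda\quad\text{for every cycle $\sigma$ in $\Sigma^\circ$ that is non-zero in $H_1(\Sigma,\Z)$.}
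\end{equation}
\end{lemma}

\subsection{Growth exponents and weak convergence of zeros}

For a path $\gamma$ in $C$, let $T_n(\gamma)$ be the matrix that takes the initial value of a solution to its value after continuation along $\gamma$. A \emph{Floquet solution} attached to a point over $a_k$ is a non-zero solution $y_n$ that is multiplied by the corresponding $\mu_n$ after one turn around $a_k$. Polynomial solutions are of this kind. We regard $y_n$ as a function on the universal cover of $C$, normalized by $|y_n(z_0)|=1$. We fix a non-zero linear form $\ell$ on $\C^r$ and denote by $\nu_n$ the zero counting measure of $\ell(y_n)$, divided by $n$.

\begin{theorem}\label{weak1}
Suppose that the spectral curve is generic.
\begin{enumerate}
\item[\rm(a)] For every path $\gamma$ in $C$, the $n$th roots of the singular values of $T_n(\gamma)$ converge. If $\gamma$ is closed, so do the $n$th roots of the moduli of its eigenvalues.
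\item[\rm(b)] Let $y_n$ be the Floquet solution attached to a fixed point over a pole. Then $\frac1n\log|y_n|$ converges locally uniformly to a subharmonic function $u$, and $\nu_n\to\nu=\frac1{2\pi}\Delta u$ in the weak$^*$ sense. Away from the branch points we have locally
\begin{equation}\label{umax}
u(z)=\max_i\Big(\kappa_i+\Re\int^z\lambda_i\Big),\qquad \kappa_i\in[-\infty,\infty).
\end{equation}
The measure $\nu$ is carried by analytic arcs along which some $\lambda_i-\lambda_j$ is purely imaginary, and there $d\nu=|\lambda_i-\lambda_j|/2\pi$.
\end{enumerate}
All these limits depend on the sequence $(A_n)$ only through $(\Sigma,\lambda)$.
\end{theorem}

By Lemma \ref{ae} this covers almost every system. It does not cover the polynomials of \cite{KM}, whose exponents are real. For the general case, let $\boldsymbol\mu_n$ be the list of all multipliers, and assume that
\begin{equation}\label{profile}
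\chi(Q)=\lim_{n\to\infty}\frac1n\log|Q(\boldsymbol\mu_n)|\in[-\infty,\infty)
\end{equation}
exists for every Laurent polynomial $Q$ with integer coefficients. This can always be arranged by passing to a subsequence. Let $\Lambda$ be the countable additive group generated by the finite values of $\chi$.

\begin{theorem}\label{weak2}
Suppose that \eqref{profile} and \eqref{G} hold. Then part {\rm(a)} of Theorem \ref{weak1} holds. Part {\rm(b)} holds whenever the multiplier $\mu$ of the chosen point satisfies $\chi(\mu-\mu')>-\infty$ for the multipliers $\mu'$ of the other points over the same pole. The limits depend only on $(\Sigma,\lambda)$ and $\chi$.
\end{theorem}

The theorem is valid along subsequences as well.

\begin{remark}
If $\Sigma$ has genus zero, then \eqref{G} is void and only the local exponents matter. This is the case for the Jacobi equation. The three rates $r_\alpha$, $r_\beta$, $r_{\alpha+\beta}$ of \cite{KM} are the values of $-\chi(\mu-1)$ for the three non-trivial multipliers, and the results of \cite{KM} show that the dependence on $\chi$ is real. There the coefficients are explicit, so that these three values suffice.

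If $\ell(y_n)$ is a polynomial, then $\nu_n$ converges on all of $\C$. Indeed, the functions $\frac1n\log|\ell(y_n)|$ are then subharmonic across the finite poles, and their $L^1_{\rm loc}$ convergence extends over these points.
\end{remark}

\subsection{Strong asymptotics away from the branch points}

We take paths in $\Sigma^*$ up to homology with fixed endpoints, and agree that inserting a small loop around a ramification point multiplies a path by $-1$. For $z\in C$ not a branch point, consider the formal sums $F=\sum c_\sigma\sigma$, $c_\sigma\in\Z$, of paths joining points over $z$, in which only finitely many terms have size above any given bound. They form a ring under concatenation from right to left. We view $F$ as a matrix whose $(i,j)$ entry collects the paths from $z^{(j)}$ to $z^{(i)}$, and we put $\sz(F)=\max\{\sz(\sigma):c_\sigma\ne0\}$. When $z$ moves, the endpoints of the paths are dragged along.

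A \emph{network} $\Gamma$ is a finite collection of compact co-oriented arcs in $C$, called \emph{walls}, with finitely many crossings. Ends and crossings of walls are \emph{vertices}. Each wall carries a jump $J=1+c\sigma$, where $c\in\Z$ and $\sigma$ is a path that is dragged along the wall and has negative size, except at a branch point.

Let $\gamma$ be a path from $z_0$ to $z_1$ that avoids the vertices and branch points and is cut transversally by the walls into pieces $\gamma_0,\dots,\gamma_k$. Let $L(\gamma_j)$ be the sum of the $r$ lifts of $\gamma_j$, and define the integers $c_\sigma(\gamma)$ by
\begin{equation}\label{lift}
L(\gamma_k)J_k^{\pm1}L(\gamma_{k-1})\cdots J_1^{\pm1}L(\gamma_0)=\sum_\sigma c_\sigma(\gamma)\,\sigma .
\end{equation}
The signs are given by the directions of crossing. We also put $\len(\gamma)=\int_\gamma\max_i|\lambda_i|$.

Finally, fix a nowhere vanishing holomorphic eigenvector $v$ of $A$ on the open surface $\Sigma^*$. On compact sets and for large $n$, let $\lambda^{(n)}$ be the nearby eigenvalue of $A_n\,dz$, let $v_n$ be the spectral projection of $v$ to its eigenline, and let $v_n^*$ be the left eigenvector with $v_n^*v_n=1$. The matrix with columns $v_n(z^{(i)})$ is denoted by $V_n(z)$.

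\begin{theorem}\label{strong}
For every $M>0$ there is a network $\Gamma$, depending only on $(\Sigma,\lambda)$ and $M$, with the following property. There are matrices $G_n(z)$, for $z\in C\setminus\Gamma$, and non-zero numbers $X_n(\sigma)$, for paths $\sigma$ in $\Sigma^*$ with endpoints over $C\setminus\Gamma$, such that the following holds as $n\to\infty$.
\begin{enumerate}
\item[\rm(a)] $X_n$ is multiplicative and depends only on the homology class. It equals $-1$ on a small loop around a ramification point, and exactly $\mu_n$ on a small positive loop around a point over a pole.
\item[\rm(b)] $G_n(z)=V_n(z)(I+O(1/n))$, and
\[
X_n(\sigma)=\exp\Big(\int_\sigma\big(n\lambda^{(n)}-v_n^*\,dv_n\big)\Big)\Big(1+O\Big(\frac1n\Big)\Big).
\]
\item[\rm(c)] For every path $\gamma$ as in \eqref{lift},
\begin{equation}\label{main}
\big(G_n(z_1)^{-1}T_n(\gamma)G_n(z_0)\big)_{ij}=\sum_\sigma c_\sigma(\gamma)X_n(\sigma)+O\big(e^{n(\len(\gamma)-M)}\big).
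\end{equation}
The sum is finite and runs over the paths from $z_0^{(j)}$ to $z_1^{(i)}$ with $\sz(\sigma)\ge\len(\gamma)-M$.
\end{enumerate}
\end{theorem}

\begin{remark}
For a closed path the matrices $G_n$ cancel in the trace. So, to any exponential order, $\tr T_n(\gamma)$ is a Laurent polynomial with integer coefficients in the numbers $X_n$. This is the form of the connection formula predicted in \cite{GMN,HN}. Our walls, unlike those of \cite{GMN}, need not be trajectories of $\lambda_i-\lambda_j$, and some of them carry closed paths. This freedom is what removes the need for genericity.
\end{remark}

\begin{remark}
Sections 4--6 use only the local form of the equation and the compactness of the base. Thus Theorem \ref{strong} and Theorem \ref{weak1}(a) hold, with the same proof, for a pencil of holomorphic connections $\nabla-nA$ on a compact Riemann surface, provided $A$ satisfies (H2). One replaces $dv_n$ by $\nabla v$. This is the setting of \cite{KNPS}.
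\end{remark}

\section{Proof of Lemma \ref{ae}}

Put $\Pi(z)=\prod_{k\ge1}(z-a_k)$ and $d=m-1$. Then $\Pi A$ runs through all matrix polynomials of degree at most $d$, and
\[
P(z,y)=\det(y-\Pi A)=y^r+b_1(z)y^{r-1}+\dots+b_r(z),\qquad\deg b_i\le id .
\]
In the affine space of all such $P$ there is a non-empty Zariski open set on which $P$ is irreducible, its roots over the poles are simple, and its discriminant has only simple zeros. For the last property, note that the $1$-jet of $P$ at a given $z$ is arbitrary and that a multiple zero at $z$ imposes two conditions on it. Such a $P$ defines a smooth curve of genus $g=(r-1)(rd-2)/2$. By a theorem of Beauville \cite{Be}, every $P$ with smooth spectral curve is the characteristic polynomial of a matrix polynomial of degree at most $d$. Hence the map $A\mapsto P$ is dominant, and it is enough to consider almost every $P$.

A variation $\dot P$ changes $\lambda$ by $-\dot P\,dz/(\Pi\,\partial_yP)$. This differential has at most simple poles over $a_0,\dots,a_m$ and no other poles. The correspondence is injective, and
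\[
\sum_{i=1}^r(id+1)=g+r(m+1)-1 .
\]
So every differential with at most such poles arises. These differentials and their conjugates span $H^1(\Sigma^\circ,\C)$. Therefore the period of $\lambda$ over a non-zero cycle is a non-constant holomorphic function of $P$, and its real part takes a given value only on a null set. There are countably many cycles, and the first assertion follows.

The variations that keep the residues fixed give all holomorphic differentials on $\Sigma$. The same argument then proves the second assertion. \qed

\section{A model Riemann--Hilbert problem}

\subsection{Sizes and local models}

Let $K$ be the ring of complex sequences $x=(x_n)$, considered for large $n$, whose \emph{size}
\[
\sz(x)=\limsup_{n\to\infty}\frac1n\log|x_n|
\]
is less than $+\infty$. Then $\sz(x+y)\le\max(\sz(x),\sz(y))$ and $\sz(xy)\le\sz(x)+\sz(y)$. We need the multiplicative groups
\[
K_0^\times=\{x:\tfrac1n\log|x_n|\to0\},\qquad K_\eps^\times=\{x:\sz(x-1)<-\eps\},\quad\eps>0 .
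\]
For $\eps>0$ the group $K_\eps^\times$ is divisible.

We work with local systems of free $K$-modules in which each horizontal section $y$ has a size $\sz_z(y)$, continuous in $z$. The size of a homomorphism is $\sz_z(h)=\sup_y(\sz_z(hy)-\sz_z(y))$. The main example is the system $\VV$ on $C$ of sequences of solutions of \eqref{sys}, with
\[
\sz_z(y)=\limsup_{n\to\infty}\frac1n\log|y_n(z)|<+\infty .
\]

For a small disc centered at $p\in\overline\C$ we define a \emph{local model} $\MM$. If $p$ is not a branch point, $\MM$ has one generator $e_i$ for each sheet, and
\begin{equation}\label{diag}
\sz_z\Big(\sum c_ie_i\Big)=\max_i\big(\sz(c_i)+\phi_i(z)\big),\qquad \phi_i=\Re\int^z\lambda_i .
\end{equation}
If $p$ is a pole, the center is removed, and the monodromy of $e_i$ is the multiplier of the $i$th sheet.

If $p$ is a branch point, choose a coordinate $\zeta$ in which the two ramified branches of $\lambda$ are $d(\psi\pm\zeta^{3/2})$, with $\psi$ holomorphic. For $k\in\Z/3$, let $R_k$ be the ray $\arg\zeta=2\pi k/3$ and $S_k$ the closed sector of opening $2\pi/3$ bisected by $R_k$. Put $\tau_k=-\Re\zeta^{3/2}$, using the branch that is positive on $R_k$ and is cut along $-R_k$. Then $\tau_k$ is continuous, $\tau_k\le0$ on $S_k$, and $\tau_k+\tau_{k+1}=0$ on $S_k\cup S_{k+1}$. The \emph{Airy block} is generated by $y_0,y_1,y_2$ with the relation $y_0+y_1+y_2=0$, and
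\begin{equation}\label{airy}
\sz_\zeta(ay_k+by_{k+1})=\Re\psi+\max\big(\sz(a)+\tau_k,\ \sz(b)+\tau_{k+1}\big)\quad\text{on }S_k\cup S_{k+1}.
\end{equation}
The model $\MM$ is the direct sum of this block and of $r-2$ generators as in \eqref{diag}. The size of a vector is the largest size of its components.

The Airy block can be described by jumps. Between $R_k$ and $R_{k+1}$, attach $y_k$ and $y_{k+1}$ to the two sheets. Glue across $R_k$ by $y_k\mapsto y_k$ and $y_{k-1}\mapsto-y_{k+1}$. This gives a local system of rank one on the punctured double cover. Just before $R_k$, one positive turn in the base takes $y_{k-1}$ to $y_k$, and two turns take it to $-y_{k-1}$. Since $y_{k-1}=-y_{k+1}-y_k$, the Airy block is recovered from this local system by the jumps
\begin{equation}\label{stokes}
J=1-\sigma\quad\text{on } R_0,R_1,R_2,\qquad \sz(\sigma)=-2|\zeta|^{3/2},
\end{equation}
for counterclockwise crossing. Here $\sigma$ is the lift of the positive circle through $\zeta$ that starts on the sheet of $y_{k-1}$.

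\subsection{Choice of contour}

At a vertex that is not a branch point, the \emph{defect} is the ordered product of the jumps $J^{\pm1}$ met on a small circle, minus $1$.

\begin{proposition}\label{network}
For every $M$ there is a network that near each branch point consists of the three walls \eqref{stokes}, and whose defects all have size less than $-M$.
\end{proposition}

\begin{proof}
Take $\rho$ small and remove from $\overline\C$ the discs $|\zeta|<\rho$ around the branch points. Call the remaining set $\Omega$, and put $\eps_0=2\rho^{3/2}$.

We claim that there is $\delta\in(0,\eps_0/2]$ with the following property. From every interior point of $\Omega\cap C$, and for all $i\ne j$, there is an arc in the interior of $\Omega\cap C$ along which
\[
f=\Re F,\qquad F=\int(\lambda_i-\lambda_j),
\]
starts at $0$, stays below $\eps_0/2$, and ends below $-\delta$.

Near a pole of $\lambda_i-\lambda_j$ we follow the line of steepest descent, which does not reach the pole while $f$ drops by a bounded amount. The remaining points and pairs of sheets lie in a compact set, so it suffices to show that $f$ has no local minimum on $\Omega$. In the interior this follows from (H2). On a circle $|\zeta|=\rho$ we have $\Re(1+\zeta F''/F')>0$ for small $\rho$, since $1+\zeta F''/F'$ tends to $1$ or $3/2$ as $\zeta\to0$. At a local minimum $\zeta F'$ would be real and positive. The second derivative of $f$ along the circle would then be $-\zeta F'\,\Re(1+\zeta F''/F')<0$, which is impossible. This proves the claim.

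Start with the walls \eqref{stokes}, ended at $|\zeta|=2\rho$. Suppose that we have a network in which every $J-1$ has size at most $-\eps_0$ in $\Omega$, and all defects have size at most $-\eps$, where $\eps\ge2\eps_0$. This is true at the start. We add walls in the interior of $\Omega$, in general position, so as to replace $\eps$ by $\eps+\delta$. Only finitely many terms $c\sigma$ of the defects have size greater than $-\eps-\delta$, and these have to be removed.

If $\sigma$ joins two different sheets, we draw from its vertex an arc as in the claim. We give it the jump $1\pm c\sigma$, with the sign that cancels the term. The defect at the free end has size less than $-\eps-\delta$.

For the closed paths we use determinants. The determinant of a jump is constant along its wall and equals $1$ for the walls \eqref{stokes}. Each wall contributes reciprocal factors at its two ends. So if $F_v$ is the defect at the vertex $v$, then $\prod_v\det(1+F_v)=1$, and $\sum_v\tr F_v$ has size at most $-2\eps$. Hence the coefficients of each closed class $\sigma$ that we must remove, summed over all vertices and sheets, add up to zero. Since $\pi^{-1}(\Omega\cap C)$ is connected, we can join occurrences of $\sigma$ with opposite signs by paths in this set. Their projections are made into walls with jumps $1\pm\sigma$. The size of a closed path does not change when it is dragged.

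On all new walls $J-1$ has size at most $-\eps+\eps_0/2\le-\eps_0$. At a new crossing the defect comes from a commutator, and it has size at most $-\eps+\eps_0/2-\eps_0\le-\eps-\delta$. At an old vertex the chosen terms cancel. The new terms created there are products of a new path with at least one further $J^{\pm1}-1$, so they have size at most $-\eps-\eps_0$. This completes the step, and finitely many steps prove the proposition.
\end{proof}

From now on $M$ and this network $\Gamma$ are fixed. We write $\Gamma_0$ for the finite set of vertices that are not branch points.

\subsection{The model problem}

A local system $\LL$ of free $K$-modules of rank one on $\Sigma^*$ is \emph{admissible} if its local monodromies are those in Theorem \ref{strong}(a), and its sizes have the form \eqref{diag} on each sheet. Then transport along a path $\sigma$ has size $\sz(\sigma)$.

Admissible systems exist. Choose differentials of the third kind $\omega_n\to\lambda$ on $\Sigma$ with residues $\theta_n$; this is possible because $\sum_k\tr A_{k,n}=0$. Take the sections $\exp(n\int\omega_n)$ and twist them by a sign character equal to $-1$ around the ramification points, whose number is even.

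Let $\WW(\LL)$ be the local system on $C\setminus\Gamma_0$ obtained as follows. Off $\Gamma$ its fiber is $\bigoplus_i\LL_{z^{(i)}}$, with the size \eqref{diag}. Across a wall it is glued by the jump $J$, in which paths act by transport in $\LL$. The jumps preserve sizes. By \eqref{stokes}, the system extends over the branch points, where it is the local model. Its transport along $\gamma$ is \eqref{lift}, evaluated in $\LL$. Evaluation does not increase sizes. This applies to the series for $J^{-1}$ too, because its remainders have arbitrarily negative size.

\section{Transformations of the Riemann--Hilbert problem}

We write $h\equiv h'\pmod\eps$ at $z$ if $\sz_z(h-h')<-\eps$. Let $h(z)$ be a family of homomorphisms between the fibers of two local systems. We call it \emph{$\eps$-flat} if every $z$ has a neighborhood in which the horizontal continuation of $h(z)$ is congruent to $h(z')$ modulo $\eps$ at each point $z'$. No other regularity in $z$ is required. An \emph{$\eps$-isomorphism}, for $\eps>0$, is an $\eps$-flat family of isomorphisms that preserve sizes.

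Products and inverses of $\eps$-isomorphisms are $\eps$-isomorphisms, and so is any family that is congruent to one modulo $\eps$. In particular, $\eps$-isomorphisms that are defined on the sets of an open cover and are congruent on overlaps can be glued by choosing one of them at each point.

We will often use the following \emph{propagation principle}. Let $h$ be $\eps$-flat, or let it be one entry or block of an $\eps$-flat family. Suppose that the sizes of the horizontal sections in which $h$ takes its values do not increase along an arc from $z'$ to $z$. Then
\begin{equation}\label{prop}
h(z)\equiv h(z')\pmod\eps\quad\text{at } z .
\end{equation}
Indeed, by compactness the difference is a finite sum of terms, each of size less than $-\eps$ at some point of the arc, and hence at $z$.

\subsection{Local parametrices}

We start with a version of the classical block splitting of a system \cite{Wa}. The subscripts $d$ and $o$ denote the block diagonal and the off-diagonal part of a matrix.

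\begin{lemma}\label{split}
Let $\partial$ be $d/dz$ or $z\,d/dz$. Let $B_n\to B$ be holomorphic matrices near $0$ such that $[B_n]_o=O(1/n)$ and the diagonal blocks of $B(0)$ have disjoint spectra. Then there are $\rho,c>0$ and off-diagonal polynomials $H_n=O(1/n)$ such that, with $D_n=[B_n(I+H_n)]_d$,
\[
\tfrac1n\partial H_n-B_n(I+H_n)+(I+H_n)D_n=O(|z/\rho|^{cn}),\qquad|z|\le\rho .
\]
\end{lemma}

\begin{proof}
With $E=B_n-B(0)$, the left-hand side is
\[
\tfrac1n\partial H-[B(0),H]-[E(I+H)]_o+H[E(I+H)]_d .
\]
We look for a polynomial $H$ of degree at most $cn$ for which all Taylor coefficients of degree at most $cn$ of this expression vanish. Use the norm $\|\sum H_kz^k\|=\sum|H_k|\rho^k$, with $\rho<1$. On such polynomials $\frac1n\partial$ has norm at most $c/\rho$. The map $H\mapsto[B(0),H]$ is invertible on off-diagonal matrices, and $\|E\|=O(\rho)+o(1)$. So if first $\rho$ and then $c$ are chosen small, the equation is a fixed point problem for a contraction of the unit ball, and its solution is $O(1/n)$. The remainder has bounded norm and vanishes to order greater than $cn$.
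\end{proof}

\begin{proposition}\label{charts}
Every $p\in\overline\C$ is the center of a disc on which there are $M$-isomorphisms $\Phi_p:\MM\to\VV$ and $\Psi_p:\MM\to\WW(\LL)$, away from the poles and $\Gamma_0$. The disc does not depend on the admissible system $\LL$.
\end{proposition}

\begin{proof}
For $\WW(\LL)$ this is clear at the poles, at the branch points and off $\Gamma$. At another point of $\Gamma$ we use the generators of one adjacent region, and continue them around $p$ across the walls. On a small disc the jumps preserve sizes, and the mismatch after a full turn has size less than $-M$ by Proposition \ref{network}.

For $\VV$ we construct approximate solutions. If $p$ is neither a pole nor a branch point, we substitute $Y=V_n\widetilde Y$ and apply Lemma \ref{split} with blocks of size one. This gives
\begin{equation}\label{frame}
F_n=V_n(I+H_n)\exp\Big(n\int_p^zD_n\Big),\qquad nD_{n,ii}\,dz=n\lambda_i^{(n)}-v_n^*\,dv_n+O(1/n).
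\end{equation}
The columns of $F_n$ have the sizes \eqref{diag}.

Let $p$ be a pole, placed at $z=0$. By (H1), the spectral projections of $zA_n$ give convergent holomorphic frames in which $A_n$ is block diagonal, each block being $\theta_nI/z$ plus a holomorphic matrix. We apply Lemma \ref{split} with $\partial=z\,d/dz$. Since $B_n(0)$ is block diagonal, $D_n(0)=B_n(0)$. So each block of $D_n/z$ is again $\theta_nI/z$ plus a convergent holomorphic matrix. By (H2) the limit of this matrix has simple eigenvalues at $0$, and we treat it as in the previous case. The resulting approximate solutions have the sizes \eqref{diag}, and their monodromies are exactly the multipliers.

Let $p$ be a branch point. We apply Lemma \ref{split} with one block of size two, and remove the trace of this block by a scalar factor of size $\Re\psi$. What is left is a traceless system whose limit has the eigenvalues $\pm d\zeta^{3/2}$. Fix a small disc, and let $\zeta_k$ be the point of $R_k$ on its boundary. Let $y_k$ be the exact solution of this system whose value at $\zeta_k$ is $e^{n\tau_k(\zeta_k)}$ times the limiting eigenvector that corresponds to $\tau_k$.

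Every point of the open disc outside $-R_k$ can be reached from $\zeta_k$ by an arc that avoids $-R_k$ and on which $\tau_k$ has positive derivative. This is seen at once in the variable $\zeta^{3/2}$. Along such an arc, the ratio $\omega$ of the two components of $y_k$ in the limiting eigenbasis satisfies
\[
\dot\omega=-n\big(\kappa\omega+o(1)(1+|\omega|^2)\big),\qquad\Re\kappa>0 .
\]
Hence $\omega=o(1)$ and $\frac1n\log|y_k|\to\tau_k$. By Gronwall's inequality the last limit holds on the whole disc.

Inside $S_k$ the solutions $y_k$ and $y_{k+1}$ are close in direction to different eigenvectors, and $\tau_k+\tau_{k+1}=0$. So their Wronskian belongs to $K_0^\times$. After multiplying the $y_k$ by elements of $K_0^\times$ we therefore have $y_0+y_1+y_2=0$. The upper bound in \eqref{airy} is the triangle inequality. The lower bound follows by taking Wronskians with $y_k$ and $y_{k+1}$.

In all three cases, let $\Phi_p(z)$ send an element of $\MM$ to the exact solution that has the same value at $z$ as the corresponding approximate solution. This map preserves sizes. The approximate solutions satisfy \eqref{sys} with a relative error $O(n|z/\rho|^{cn})$ in the local coordinate. By Gronwall's inequality, $\Phi_p$ is $M$-flat where $c\log|z/\rho|<-M-1$.
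\end{proof}

\subsection{Improving a local isomorphism}

For a disc $U$ in a local coordinate, $tU$ is the concentric disc with $t$ times its radius.

\begin{lemma}\label{local}
For every $p$ and every sufficiently small closed disc $U$ centered at $p$, there is $\delta_p>0$ with the following property. Every $\eps$-automorphism $g$ of $\MM$ over $U\setminus\Gamma_0$ is congruent modulo $\eps$, on $\frac12U$, to an $(\eps+\delta_p)$-automorphism.
\end{lemma}

\begin{proof}
We treat the entries, or blocks, of $g$ separately.

A diagonal entry of rank one has constant weight $\phi_i-\phi_i=0$. By \eqref{prop} it is congruent to a horizontal section.

Consider next an entry $(i,j)$ for which $\lambda_i-\lambda_j$ is finite and non-zero at $p$. It takes values in a trivial local system; at a pole this is so because the two multipliers are equal. The function $\phi_i-\phi_j$ is almost linear on $U$. Let $z'$ be the point of $\partial U$ in the direction of its gradient at $p$. Then $\phi_i-\phi_j$ has negative derivative along every segment from $z'$ to a point of $\frac12U$. This remains true if the segment is bent slightly to avoid $\Gamma_0$ or the pole. By \eqref{prop} we may replace the entry by the horizontal continuation of its value at $z'$. The same argument applies to the blocks between the Airy block and another sheet, since the Lipschitz constant of the $\tau_k$ tends to zero with the radius of $U$.

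Suppose that $\lambda_i-\lambda_j$ has a pole at $p$. For $z\in\frac12U$, follow the line of steepest ascent of $\phi_i-\phi_j$ until this function has grown by $\delta_p$, and call the endpoint $z^+$. For small $\delta_p$ the line stays in $U\setminus\{p\}$, because it is a trajectory of a holomorphic vector field vanishing at $p$. We replace $g_{ij}(z)$ by $g_{ij}(z^+)$, transported back to $z$. The new entry is congruent to the old one by \eqref{prop}. It is $(\eps+\delta_p)$-flat, because the transport lowers sizes by $\delta_p$.

It remains to consider the endomorphisms $h$ of the Airy block. Normalize $\det(y_k,y_{k+1})=1$ and put $q_{ab}(h)=\det(hy_a,y_b)$. By \eqref{airy},
\begin{equation}\label{qq}
\sz_\zeta(h)=\max_{a,b\in\{k,k+1\}}\big(\sz(q_{ab}(h))-\tau_a-\tau_b\big)\quad\text{on }S_k .
\end{equation}
The forms $q_{00}$, $q_{11}$, $q_{22}$ and the trace are a basis of the linear forms on $2\times2$ matrices. Let $\zeta_k=R_k\cap\partial U$. Choose the horizontal section $g_0$ so that $h=g-g_0$ satisfies
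\[
q_{kk}(h(\zeta_k))=0\quad(k=0,1,2),\qquad\tr h(0)=0 .
\]
The weight $-2\tau_k$ decreases along $R_k$ from $\zeta_k$ to $0$. So \eqref{prop} gives $\sz(q_{kk}(h(0)))<-\eps$ for each $k$, and therefore $\sz_0(h(0))<-\eps$.

Now let $\zeta\in S_k$. For $(a,b)\ne(k,k)$, the weight $-\tau_a-\tau_b$ in \eqref{qq} does not increase along the radius from $0$ to $\zeta$. For $a=b=k$, it does not increase along the arc from $\zeta_k$ to $\zeta$ that is straight in the variable $\zeta^{3/2}$. By \eqref{prop} all four terms of \eqref{qq} are less than $-\eps$. Thus $g\equiv g_0\pmod\eps$.
\end{proof}

\subsection{Matching with the model}

\begin{proposition}\label{match}
There are an admissible system $\LL$ and an $M$-isomorphism $g:\WW(\LL)\to\VV$ over $C\setminus\Gamma_0$.
\end{proposition}

\begin{proof}
For each $p$ choose a closed disc $U_p$ to which Proposition \ref{charts} and Lemma \ref{local} apply. We require that it contains no pole or branch point other than $p$, and that the discs around the poles and branch points are pairwise disjoint. If $p$ is not a branch point, we also require that the paths on the walls that meet $U_p$ have negative size on all of $U_p$. Keep finitely many $p$ such that the open discs $U_p'=\frac14U_p$ cover $\overline\C$. Each overlap then lies in a disc with a model of type \eqref{diag} whose center is not a pole.

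By compactness there is $\delta>0$, with $M/\delta$ an integer, that has the following three properties.
\begin{enumerate}
\item[(i)] $\delta\le\delta_p$ for all $p$.
\item[(ii)] If $p$ is not a branch point, the paths on the walls that meet $U_p$ have size less than $-\delta$ on $U_p$.
\item[(iii)] For $z\in U_p'\cap U_q'$ with $p\ne q$, and for $i\ne j$, there is an arc in $\frac12U_p\cap\frac12U_q$ that ends at $z$ and along which $\phi_i-\phi_j$ decreases monotonically by more than $\delta$.
\end{enumerate}
The number $\delta$ does not depend on $\LL$. For $\eps=0,\delta,\dots,M-\delta$ in turn we construct an admissible system and an $(\eps+\delta)$-isomorphism.

\emph{Local isomorphisms.} For $\eps=0$ we take any admissible $\LL$ and put $g_p=\Phi_p\Psi_p^{-1}$. For $\eps>0$ we have $\LL$ and an $\eps$-isomorphism $g$ from the previous stage. Lemma \ref{local}, applied to $\Phi_p^{-1}g\Psi_p$, gives $(\eps+\delta)$-isomorphisms $g_p:\WW(\LL)\to\VV$ on $\frac12U_p$ that are congruent to $g$ modulo $\eps$. In both cases
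\[
h_{qp}=g_q^{-1}g_p-1
\]
is $(\eps+\delta)$-flat on $\frac12U_p\cap\frac12U_q$. It has size at most $0$ if $\eps=0$, and less than $-\eps$ otherwise.

\emph{The overlaps are diagonal.} Write $h_{qp}$ in a model of type \eqref{diag} for $\WW(\LL)$, and let $z\in U_p'\cap U_q'$. The $(i,j)$ entry, $i\ne j$, has size at most $-\eps$ at the initial point of the arc in (iii). Its horizontal continuation therefore has size less than $-\eps-\delta$ at $z$. By \eqref{prop}, the entry itself has size less than $-\eps-\delta$ at $z$.

By (ii), conjugation by a jump does not change $h_{qp}$ modulo $\eps+\delta$. So $h_{qp}$ is also diagonal, modulo $\eps+\delta$, with respect to the decomposition $\bigoplus_i\LL_{z^{(i)}}$. We conclude that
\begin{equation}\label{cocycle}
g_q^{-1}g_p\equiv x_{qp}\pmod{\eps+\delta}\quad\text{on }U_p'\cap U_q',
\end{equation}
where $x_{qp}$ is a locally constant function on $\pi^{-1}(U_p'\cap U_q')$ with values in $K_\eps^\times/K_{\eps+\delta}^\times$, acting diagonally. It extends over the points of $\Gamma_0$, since a punctured disc is connected. By \eqref{cocycle}, the $x_{qp}$ form a cocycle on the compact surface $\Sigma$.

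\emph{Change of $\LL$.} The group $K_{\eps+\delta}^\times$ is divisible, so the quotient map from $K_\eps^\times$ has a homomorphic section. We use it to lift $(x_{qp})$ to a cocycle with values in $K_\eps^\times$. This cocycle defines a local system $\mathcal N$ of rank one on $\Sigma$, with generators $e_p$ over $U_p'$ such that $e_p=x_{qp}e_q$. The system $\LL'=\LL\otimes\mathcal N$ is admissible, because $\mathcal N$ has no monodromy at the ramification points or over the poles.

Define $\iota_p:\WW(\LL')\to\WW(\LL)$ on $U_p'$ by $y\otimes e_p\mapsto y$, using one side at the points of a wall. Under this identification, the action of a path on a wall is multiplied by an element of $K_\eps^\times$. By (ii), the jumps of the two systems agree modulo $\eps+\delta$. On the disc of a branch point they agree exactly, since the paths in \eqref{stokes} stay over that disc. Hence $\iota_p$ is an $(\eps+\delta)$-isomorphism.

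On overlaps $\iota_q=x_{qp}\iota_p$, and \eqref{cocycle} gives
\[
g_q\iota_q=g_qx_{qp}\iota_p\equiv g_p\iota_p\pmod{\eps+\delta}.
\]
So the maps $g_p\iota_p$ glue to an $(\eps+\delta)$-isomorphism from $\WW(\LL')$ to $\VV$.
\end{proof}

\section{Asymptotics: proofs of the theorems}

\subsection{Proof of Theorem \ref{strong}}

Take $\LL$ and $g$ from Proposition \ref{match}. Let $p\in C\setminus\Gamma_0$ be a point that is not a branch point. Then $\Phi_p^{-1}g\Psi_p$ is an $M$-automorphism of the model \eqref{diag}. As in the proof of Proposition \ref{match}, near $p$ it differs from a constant diagonal matrix with entries in $K_0^\times$ by a matrix of negative size. Thus, near $p$, the map $g$ sends a horizontal generator of $\LL$ on the $i$th sheet to a fixed multiple of the $i$th column of \eqref{frame}, up to an exponentially small relative error.

For $z\notin\Gamma$, let $e(z^{(i)})$ be the generator of $\LL_{z^{(i)}}$ for which the value at $z$ of the solution $g(z)e(z^{(i)})$ is mapped to $1$ by $v_n^*(z^{(i)})$. Let $G_n(z)$ have these values as its columns. Define $X_n(\sigma)$ by requiring that transport in $\LL$ along $\sigma$ takes $e(\sigma(0))$ to $X_n(\sigma)e(\sigma(1))$.

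Part (a) is the admissibility of $\LL$. Part (b) follows from \eqref{frame} for short paths, and for all paths by multiplicativity.

For part (c), let $W(\gamma)$ denote transport in $\WW(\LL)$. By the local models, transport along any arc $\gamma'$ has size at most $\len(\gamma')$, both in $\VV$ and in $\WW(\LL)$. Since $g$ is $M$-flat, $T(\gamma)g(z_0)-g(z_1)W(\gamma)$ is a finite telescoping sum. Each of its terms is the composition of a transport in $\WW(\LL)$ along an initial part of $\gamma$, a homomorphism of size less than $-M$, and a transport in $\VV$ along the rest of $\gamma$. So the sum has size less than $\len(\gamma)-M$. The matrix of $W(\gamma)$ in the generators $e$ is \eqref{lift} with $\sigma$ replaced by $X_n(\sigma)$. The terms with $\sz(\sigma)<\len(\gamma)-M$ can be absorbed in the error, and we obtain \eqref{main}. \qed

\subsection{Proof of Theorem \ref{weak2}}

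Let $F$ be a finite integer combination of cycles in $\Sigma^*$. We group its terms according to their classes in $H_1(\Sigma,\Z)$. By Theorem \ref{strong}(a),
\[
F(X_n)=\sum_kX_n(\sigma_k)Q_k(\boldsymbol\mu_n),
\]
where the $\sigma_k$ have distinct classes and the $Q_k$ are Laurent polynomials with integer coefficients. The $k$th term has the growth exponent $\sz(\sigma_k)+\chi(Q_k)$. By \eqref{G}, those exponents that are finite are distinct. Hence
\begin{equation}\label{lim}
\lim_{n\to\infty}\frac1n\log|F(X_n)|=\max_k\big(\sz(\sigma_k)+\chi(Q_k)\big).
\end{equation}
A finite combination of paths with common endpoints is one such path times a combination of cycles, so its growth exponent exists too. The same is true of each minor of the matrix of sums in \eqref{main}. These exponents depend only on $(\Sigma,\lambda)$ and $\chi$.

\emph{Part (a).} We use $|\cdot|$ for the operator norm, and note that $|\wedge^kT_n(\gamma)|\ge e^{-nk\len(\gamma)-o(n)}$. Choose $M>2r\len(\gamma)+1$. By Gronwall's inequality, moving the endpoints slightly changes $\frac1n\log|\wedge^kT_n(\gamma)|$ by a small amount, uniformly in $n$. We may therefore assume that they are off $\Gamma$, and that $\gamma$ is in general position.

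The $k\times k$ minors of the two sides of \eqref{main}, with the error term omitted, differ by at most $e^{n(k\len(\gamma)-M)+o(n)}$. This is negligible compared with the lower bound. So $\frac1n\log|\wedge^kT_n(\gamma)|$ converges for each $k$, which gives the claim for the singular values.

If $\gamma$ is closed, we let $M$ be arbitrarily large in the same argument. It shows that $\frac1n\log|\tr\wedge^kT_n(\gamma)|$ converges in $[-\infty,\infty)$, with a finite limit for $k=r$. The moduli of the eigenvalues are then given by the Newton polygon of these limits.

\emph{Part (b).} Let $\gamma_0$ be the loop around the pole, based at $z_0$, and put
\[
Z_n=\prod_{\mu'}\big(T_n(\gamma_0)-\mu_n'I\big),
\]
where $\mu'$ runs over the other $r-1$ multipliers at this pole. For large $n$ the matrix $Z_n$ has rank one, and its range is spanned by $y_n(z_0)$. Moreover $|Z_n|\ge\prod|\mu_n-\mu_n'|\ge e^{-cn}$ for some constant $c$. If $\gamma$ leads from $z_0$ to $z$, then
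\[
|y_n(z)|=|T_n(\gamma)Z_n|\,/\,|Z_n| .
\]
The numerator and the denominator are norms of linear combinations of transport matrices with common endpoints. The coefficients are polynomials in the multipliers, which are values of $X_n$ on cycles. Both norms have exponential lower bounds. By \eqref{main} with $M$ large and by \eqref{lim}, both have finite growth exponents that depend only on $(\Sigma,\lambda)$ and $\chi$. Thus $\frac1n\log|y_n|$ converges pointwise to a function $u$. By Gronwall's inequality the convergence is locally uniform, and $u$ is locally Lipschitz.

Near a point $p$ that is not a branch point, $y_n$ equals $F_nc_n$ up to an exponentially small relative error. Here $F_n$ is as in \eqref{frame} and $c_n$ is a constant vector. Every subsequence has a further subsequence along which the limits $\kappa_i=\lim\frac1n\log|c_{n,i}|$ exist. This gives \eqref{umax}. The differentials $\lambda_i$ are distinct, so outside finitely many analytic arcs a single term in \eqref{umax} dominates.

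The function $\ell(v)$ does not vanish identically on any sheet. Otherwise it would vanish on all of the connected surface $\Sigma^*$, whereas the eigenvectors over a point span $\C^r$. Hence $\frac1n\log|\ell(y_n)|\to u$ almost everywhere along the chosen subsequence. These functions are subharmonic and locally bounded above, so the whole sequence converges to $u$ in $L^1_{\rm loc}$. Taking Laplacians gives $\nu_n\to\nu$.

The description of $\nu$ follows from the jump of the normal derivative in \eqref{umax}. There is no mass at the branch points, because $u$ is Lipschitz. \qed

\subsection{Proof of Theorem \ref{weak1}}

Let $N\subset H_1(\Sigma^\circ,\Z)$ be the subgroup generated by the loops around the points over the poles. The only relation among these loops is that their sum is zero, and correspondingly the product of all multipliers is $1$. So a Laurent polynomial in $\boldsymbol\mu_n$ is a combination of monomials indexed by elements of $N$.

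If the curve is generic, distinct elements of $N$ have distinct sizes. The limits \eqref{profile} therefore exist and are determined by the curve, and $\Lambda=\sz(N)$. Since $\sz$ is injective and $H_1(\Sigma^\circ,\Z)/N=H_1(\Sigma,\Z)$, condition \eqref{G} holds. Finally, two multipliers over the same pole have different growth exponents, so that $\chi(\mu-\mu')>-\infty$. Theorem \ref{weak2} now applies. \qed

\end{document}
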